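\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\hbar}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\dpar}{d_{\parallel}}

\begin{document}

\begin{center}
{\Large\bf Borel summability of the $1/N$ expansion for two-matrix models\\[4pt] and large genus asymptotics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The genus expansion of the two-matrix model with generic polynomial potentials of arbitrary degrees is shown to be Borel summable at small 't~Hooft coupling, in all but finitely many directions. Its Borel sum reproduces the $2N$-fold eigenvalue integral exactly, for every $N\ge1$. Convergent hermitian one- and two-matrix models with a single well are included. The jump of the Borel sum across a simple singular direction is identified with the amplitude for one pair of eigenvalues to tunnel, and the large genus law $\Gamma(2g-\frac52)A^{-2g}$ predicted by instanton calculus is deduced. The proofs continue the partition function to complex $N$, using a finite dimensional differential system derived from its two-component Grassmannian.
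\end{abstract}

\section{Introduction}

Take two complex polynomials $V$, $W$ with $V(0)=W(0)=0$ and
\[
V'(x)=\sum_{m=1}^p\alpha_mx^m,\qquad W'(y)=\sum_{m=1}^q\beta_my^m,\qquad \alpha_p\beta_q\ne0,\quad pq>1,
\]
and put $S(x,y):=V(x)+W(y)-xy$. The origin is a critical point of $S$. We assume throughout that
\begin{equation}\label{hyp}
\alpha_1\beta_1\neq1,\quad\text{and $S$ vanishes at no other critical point.}
\end{equation}
Write $\gamma:=(\alpha_1\beta_1-1)^{-1}$, and let $\mathcal C$ be the finite set of nonzero critical values of $S$. A direction $\theta$ is \emph{regular} if the line $e^{i\theta}\R$ misses $\mathcal C$, and \emph{singular} otherwise. For regular $\theta$, let $\mathcal T_\theta\subset\C^2$ be the steepest descent surface through the origin on which $e^{-i\theta}S\ge0$. We study
\begin{equation}\label{ZN}
Z_N^\theta(\h):=\int_{\mathcal T_\theta}\!\cdots\int_{\mathcal T_\theta}\Delta_N(x)\Delta_N(y)\prod_{i=1}^Ne^{-S(x_i,y_i)/\h}\,dx_i\,dy_i,\qquad|\arg\h-\theta|<\frac\pi2,
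\end{equation}
where $\Delta_N$ is the Vandermonde determinant. When $S$ is replaced by its quadratic part $S_2$, the integral is denoted $Z_N^G$.

Harnad and Orlov \cite{HO} represented integrals of this type as two-component $\tau$-functions and wrote their perturbation series as sums of products of Schur functions. By 't~Hooft's argument \cite{tH,IZ}, the logarithm of the series can be regrouped as
\begin{equation}\label{genus}
\log\frac{Z_N^\theta}{Z_N^G}\sim\sum_{g\ge0}\h^{2g-2}F_g(t),\qquad t:=N\h,
\end{equation}
where $F_g$ is the generating series of two-coloured maps of genus $g$ (see Appendix \ref{appA}). At fixed $t$ this is the $1/N$ expansion. It is in general divergent, and an asymptotic series leaves terms of size $e^{-\mathrm{const}\cdot N}$ undetermined. The basic question is therefore whether the $F_g$ determine the integral. Our first result is that they do. Define the Borel transform
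\[
\mathcal B(t,\xi):=\sum_{g\ge1}F_g(t)\frac{\xi^{2g-1}}{(2g-1)!}.
\]

\begin{theorem}\label{thm1}
For each regular $\theta$ there are $\varepsilon,C>0$ with the following properties. The series $F_0(t)$ and $\mathcal B(t,\xi)$ converge for $|t|,|\xi|<\varepsilon$. The function $\mathcal B$ continues holomorphically to $|t|<\varepsilon$, $|\arg\xi-\theta|<\varepsilon$, where $|\mathcal B|\le Ce^{|\xi|/\varepsilon}$. The Borel sum
\begin{equation}\label{borel}
\mathcal F_\theta(t,\h):=F_0(t)+\int_0^{e^{i\theta}\infty}e^{-\xi/\h}\,\mathcal B(t,\xi)\,d\xi,\qquad \operatorname{Re}(e^{i\theta}/\h)>1/\varepsilon,
\end{equation}
satisfies, for every integer $N\ge1$ with $N|\h|<\varepsilon$, the exact identity
\begin{equation}\label{exact}
Z_N^\theta(\h)=Z_N^G(\h)\exp\bigl(\h^{-2}\mathcal F_\theta(N\h,\h)\bigr).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Suppose also that $V,W$ are real, that $S\to+\infty$ at infinity in $\R^2$, and that the origin is the only real critical point. Fix a sufficiently small $\theta\ne0$. There is $t_0>0$ such that, for $0<t<t_0$ and all $N\ge1$,
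\[
\log\frac{\int e^{-\frac Nt\Tr S(M_1,M_2)}dM_1dM_2}{\int e^{-\frac Nt\Tr S_2(M_1,M_2)}dM_1dM_2}
=\frac{N^2}{t^2}\Bigl(F_0(t)+\int_0^{e^{i\theta}\infty}e^{-N\xi/t}\mathcal B(t,\xi)\,d\xi\Bigr),
\]
where $M_1,M_2$ range over hermitian $N\times N$ matrices.
\end{corollary}

The one-matrix model with potential $U$ is the case $W=y^2/2$, $V=U+x^2/2$.

The second result concerns the singular directions. Call $c\in\mathcal C$ \emph{simple} if it is the only point of $\mathcal C$ on the line $c\R$ and is attained at just one critical point $(x_c,y_c)$, which is nondegenerate. Since $V'(0)=W'(0)=0$, the number $\rho:=x_cy_c/\gamma$ is nonzero. Let the subscripts $\pm$ refer to directions just above and just below $\arg c$, and write $\la f\ra_\theta:=\int_{\mathcal T_\theta}fe^{-S/\h}dx\,dy$ for a polynomial $f$. The Picard--Lefschetz formula gives
\begin{equation}\label{PL}
\la f\ra_+-\la f\ra_-=K\,e^{-c/\h}\,\la1\ra_-\bigl(f(x_c,y_c)+O(\h)\bigr),\qquad\arg\h=\arg c.
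\end{equation}
Here $K$ is the intersection number of the two vanishing cycles times a square root of the ratio of the two Hessian determinants.

\begin{theorem}\label{thm2}
Let $c$ be simple and $K\neq0$. There are functions $c(t)=c+O(t^2)$, $\mu_0(t)=1+O(t)$, $\mu_1(t),\dots$, holomorphic in a disc about $0$, and constants $K_m$ ($m\in\mathbb Z$), finitely many of them nonzero, with $\sum_mK_m=K$, such that
\begin{equation}\label{jump}
\frac{\mathcal F_+-\mathcal F_-}{\h^2}=\frac{\sum_mK_me^{2\pi imN}}{\Gamma(N)}\Bigl(\frac\rho\h\Bigr)^{N-1}e^{-c(t)/\h}\,\mu(t,\h),\qquad N:=\frac t\h\in\C.
\end{equation}
Here $\mu\sim\sum_k\mu_k(t)\h^k$, uniformly for small $t$, as $\h\to0$ in closed subsectors of $|\arg(\h/c)|<\pi/2$.

Suppose moreover that $|c|<|c'|$ for all other $c'\in\mathcal C$, and let $\delta>0$. Then for each sufficiently small $t\ne0$ with $|\arg(t/c)|\le\pi-\delta$ we have, as $g\to\infty$,
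\begin{equation}\label{largeg}
F_g(t)=\frac{\mu_0(t)}{\pi i\rho}\,\Gamma\bigl(2g-\tfrac52\bigr)\sum_mK_m\Bigl(\frac t{2\pi A_m}\Bigr)^{1/2}A_m^{3-2g}\bigl(1+O(1/g)\bigr),
\end{equation}
where $A_m:=c(t)+t\log(t/\rho)-t-2\pi imt$.
\end{theorem}

A branch of $\log(\rho/\h)$ is fixed in the sector, and $\log(t/\rho)$ means the principal value of $\log(t/\h)$ minus $\log(\rho/\h)$. The square root is principal. At positive integers $N$ the left side of (\ref{jump}) is $\log(Z_N^+/Z_N^-)$, whose leading term is the amplitude for moving one pair of eigenvalues to $(x_c,y_c)$. Thus the $A_m$ are determinations of the instanton action, and (\ref{largeg}) says that this amplitude governs the divergence of the genus expansion.

For small real couplings, (\ref{genus}) is known to be an asymptotic expansion as $N\to\infty$ \cite{EM,MS}. The $F_g$ are computed by topological recursion \cite{CEO}, and upper bounds of order $(2g)!$ for that recursion are proved in \cite{BEG}. These results do not give summability. Constructive methods give Borel summability in the coupling constant, uniformly in $N$ \cite{Ri,GK}, and in $1/N$ for the quartic vector model \cite{FGPV}. The closest earlier result known to us is the Borel summability of formal solutions of Painlev\'e-type equations with a large parameter \cite{KK}. Such equations govern the cubic and the even quartic one-matrix models.

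The $(2g)!$ growth and its explanation by tunnelling go back to Shenker \cite{Sh} and David \cite{Da}. Formulae of type (\ref{largeg}) were proposed for one-matrix models, and tested numerically, in \cite{MSW}. Recovery of finite $N$ by resummation was studied numerically in \cite{CSV}; see \cite{KRSST} for recent developments of this programme. We know of no earlier proof of either theorem for general potentials, even for one matrix.

In Section \ref{sec2} we show that the integrals (\ref{ZN}) are governed, for all $N$, by a single differential system of order $2pq-2$, in which $N$ occurs only through $t$. The construction uses operators of Kac--Schwarz type \cite{KS}, and is related to the finite differential systems and isomonodromic $\tau$-functions of \cite{BEH,BM}. In Section \ref{sec3} the system is solved for complex $N$ by the classical method for irregular singular points \cite{Wa}, keeping track of the dependence on $N$. This proves Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sec4}, and Corollary \ref{cor} in Appendix \ref{appA}.

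\subsection{Steepest descent integrals}\label{thimbles}

We use the following standard facts \cite{Br,Ph}. Give $x,y$ the weights $\frac1{p+1},\frac1{q+1}$. The part of $S$ of top weight has an isolated critical point, so $S$ is a locally trivial fibration over $\C\setminus(\mathcal C\cup\{0\})$. Let $I_f(\xi)$ be the integral of $f\,dx\wedge dy/dS$ over the cycle in $\{S=\xi\}$ that vanishes at the origin. It is holomorphic at $\xi=0$, continues along all paths avoiding the critical values, and grows at most polynomially in sectors. Moreover
\begin{equation}\label{laplace}
\la f\ra_\theta=\int_0^{e^{i\theta}\infty}e^{-\xi/\h}I_f(\xi)\,d\xi .
\end{equation}
Rotating the ray extends $\la f\ra=\la f\ra_\theta$, with its saddle point expansion, to a sector of opening greater than $\pi$ about $\theta$. With $D:=\h^2\,d/d\h$, we have
\begin{equation}\label{ibp}
\la yf\ra=\la(V'-\h\partial_x)f\ra,\qquad\la xf\ra=\la(W'-\h\partial_y)f\ra,\qquad D\la f\ra=\la Sf\ra .
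\end{equation}

Put $B_{jk}:=\la x^jy^k\ra$ and $\tau_N:=\det(B_{jk})_{0\le j,k<N}$, with $\tau_0=1$. Andr\'eief's identity gives $Z_N^\theta=N!\,\tau_N$. As $\h\to0$, the ratios $\h^{-(j+k)/2}B_{jk}/B_{00}$ tend to the moments of the Gaussian weight $e^{-S_2}$. For this weight the Wick ordered powers of $x$ and $y$ are biorthogonal, with norms $n!\gamma^n$. Hence, for fixed $N$,
\begin{equation}\label{gauss}
\tau_N=\tau_N^G\,(1+O(\h)),\qquad\tau_N^G:=Z_N^G/N!=(2\pi\h\sqrt\gamma)^N\prod_{n<N}n!\,(\gamma\h)^n,
\end{equation}
where the sign of $\sqrt\gamma$ is fixed by the orientation.

\subsection{Sectorial functions}

Let $\Theta$ be an open arc of directions. A \emph{sectorial function over} $\Theta$ is a function that is holomorphic on a set
\[
\{|t|<\varepsilon,\ 0<|\h|<\varepsilon,\ \arg\h\in\Theta'\}
\]
for each relatively compact subarc $\Theta'$, with $\varepsilon$ depending on $\Theta'$. Estimates are understood to hold uniformly on each such set, for $\varepsilon$ small enough. A function is \emph{flat} if it is $O(e^{-\kappa/|\h|})$, with $\kappa>0$ depending on $\Theta'$. It has the \emph{Gevrey expansion} $\sum f_k(t)\h^k$ if the remainder after $n$ terms is at most $C^{n+1}n!\,|\h|^n$ for all $n$.

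We quote two theorems \cite{Ba,HS}, for functions with values in the Banach space of bounded holomorphic functions of $t$.

\smallskip\noindent
(RS) \emph{Ramis--Sibuya.} Suppose that finitely many bounded sectorial functions are given over arcs covering the circle, and that their differences on the overlaps are flat. Then they have a common Gevrey expansion.

\smallskip\noindent
(W) \emph{Watson.} Suppose that $f$ has the Gevrey expansion $\sum f_k\h^k$ over an arc containing $[\theta-\frac\pi2,\theta+\frac\pi2]$. Then $\sum_{k\ge1}f_k\xi^{k-1}/(k-1)!$ converges near $0$ and continues, with at most exponential growth, to a sector about $\theta$. Its Laplace transform in the direction $\theta$ is $f-f_0$. In particular, a flat function over an arc longer than $\pi$ is zero.

\begin{lemma}\label{interp}
A bounded sectorial function over an arc longer than $\pi$ which vanishes on the lines $t=N\h$, $N=1,2,\dots$, is zero.
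\end{lemma}

\begin{proof}
For fixed $\h$ the function is bounded in $|t|<\varepsilon$ and has at least $\varepsilon/(4|\h|)-1$ zeros in $|t|\le\varepsilon/4$. On the smaller disc, the Blaschke factor of each such zero has modulus at most $8/15$. So the function is flat, and (W) applies.
\end{proof}

\section{A differential system valid for all $N$}\label{sec2}

In this section $\theta$ is regular, $N\ge0$ is a fixed integer and $t=N\h$. We take $\h$ so small that $\tau_N\tau_{N+1}\ne0$.

\subsection{The two-component Grassmannian}

Consider the subspace $\mathcal U^\circ$ of $\C((x^{-1}))\oplus\C((y^{-1}))$ formed by the pairs
\begin{equation}\label{U}
\Bigl(x^{-N}P(x),\ \ y^N\Bigl(Q(y)+\sum_{k\ge0}\la Py^k\ra\,y^{-k-1}\Bigr)\Bigr),\qquad P\in\C[x],\ Q\in\C[y].
\end{equation}
The polynomial part of such a pair records $Q$, the coefficients of $P$ in degrees $\ge N$, and the numbers $\la Py^k\ra$ for $k<N$. Since $\tau_N\neq0$, taking polynomial parts is a bijection $\mathcal U^\circ\to\C[x]\oplus\C[y]$.

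Let $\phi(x)=1+O(x^{-1})$ be the first component of the element with polynomial part $(1,0)$. Let $\chi(y)=1+O(y^{-1})$ be the second component of the element with polynomial part $(0,1)$. Dividing all first components by $\phi$ and all second components by $\chi$ gives a subspace $\mathcal U$. Its elements are again determined by their polynomial parts, and it has a basis
\begin{equation}\label{basis}
\begin{aligned}
e_j&=\Bigl(x^j+\sum_{i\ge0}a_{ij}x^{-i-1},\ \sum_{k\ge0}u_{jk}y^{-k-1}\Bigr),&&j\ge0,\\
f_k&=\Bigl(\sum_{j\ge0}v_{jk}x^{-j-1},\ y^k+\sum_{l\ge0}b_{lk}y^{-l-1}\Bigr),&&k\ge0.
\end{aligned}
\end{equation}
The normalization and Cramer's rule give
\begin{equation}\label{norm}
a_{i0}=b_{l0}=0,\qquad u_{00}=\tau_{N+1}/\tau_N,\qquad v_{00}=\tau_{N-1}/\tau_N\quad(N\ge1).
\end{equation}
For $N=0$ we have $u_{jk}=B_{jk}$ and $a=b=v=0$.

Define $\tilde V:=V-xV'$, $\psi:=D\phi/\phi$, $\tilde\psi:=D\chi/\chi$, and
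\[
\omega:=\frac tx+\h\frac{\phi'}\phi=\sum_{l\ge0}\omega_lx^{-l-1},\qquad
\tilde\omega:=\frac ty-\h\frac{\chi'}\chi=\sum_{l\ge0}\tilde\omega_ly^{-l-1}.
\]
The following operators, acting componentwise, preserve $\mathcal U$:
\begin{align*}
X&:=\bigl(x,\ W'-\tilde\omega+\h\partial_y\bigr),\qquad Y:=\bigl(V'-\omega-\h\partial_x,\ y\bigr),\\
\nabla&:=D+\bigl(\tilde V+\h(x\partial_x+1)+x\omega+\psi,\ -W+\tilde\psi\bigr).
\end{align*}
Here $\nabla$ acts on elements depending on $\h$. To check this, omit the factors $x^{-N}$, $y^N$ in (\ref{U}). By (\ref{ibp}), the resulting space is preserved by $(x,W'+\h\partial_y)$ and $(V'-\h\partial_x,y)$. Also, for $P$ independent of $\h$,
\begin{equation}\label{DB}
D\la Py^k\ra=\bigl\la\bigl(\tilde VP+\h(x\partial_x+1)P\bigr)y^k\bigr\ra+\la PWy^k\ra ,
\end{equation}
so it is preserved by $D+(\tilde V+\h(x\partial_x+1),-W)$. Conjugation by $(x^N\phi,\,y^{-N}\chi)$ turns these three operators into $X,Y,\nabla$.

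\subsection{Reduction to finitely many coordinates}

Call $u_{jk},v_{jk}$ with $j<p$, $k<q$ the \emph{basic coordinates}. The corresponding monomials $x^jy^k$ form a basis of the algebra
\[
\mathcal Q:=\C[x,y]/(V'-y,\ W'-x).
\]
We may therefore regard the basic coordinates as two linear forms $u,v$ on $\mathcal Q$.

Let $\mathcal P$ be the ring of polynomials in $\h$ and the basic coordinates, graded by $\deg u_{jk}=1$, $\deg v_{jk}=-1$, $\deg\h=0$. Let $\nn$ be the ideal generated by the products $u_{jk}v_{j'k'}$. We say that a quantity \emph{lies in} $\mathcal P$ (or $\nn$) if it is given by an element that depends only on $V$ and $W$, and not on $N$ or $\theta$. The sign $\equiv$ denotes congruence modulo $\h$ and $\nn$.

\begin{lemma}\label{closure}
\begin{enumerate}
\item[(i)] All $u_{jk}$ and $v_{jk}$ lie in $\mathcal P$, with degrees $1$ and $-1$, and $u_{jk}\equiv u(x^jy^k)$, $v_{jk}\equiv v(x^jy^k)$.
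\item[(ii)] All $a_{ij}$, $b_{lk}$ and all coefficients of $\omega,\tilde\omega,\psi,\tilde\psi$ lie in $\nn$, with degree $0$.
\item[(iii)] The derivatives $Du_{jk}$ and $Dv_{jk}$ lie in $\mathcal P$, with degrees $1$ and $-1$, and
\[
Du_{jk}\equiv u(Sx^jy^k),\qquad Dv_{jk}\equiv-v(Sx^jy^k).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Comparing polynomial parts, we find
\begin{align*}
Xe_j&=e_{j+1}+a_{0j}e_0+\sum_{m,n\ge0}\beta_{m+n+1}u_{jn}f_m,\\
Xf_k&=v_{0k}e_0+\sum_m\beta_mf_{k+m}-\sum_{l<k}\tilde\omega_lf_{k-1-l}+\h kf_{k-1}+\sum_{m,n\ge0}\beta_{m+n+1}b_{nk}f_m,
\end{align*}
where $\beta_m=0$ for $m>q$. Comparing negative powers and using (\ref{norm}) then gives
\begin{align}
a_{i,j+1}&=a_{i+1,j}-\sum_{m,n}\beta_{m+n+1}v_{im}u_{jn},\label{ra}\\
\tilde\omega_l&=-v_{00}u_{0l}-\sum_m\beta_mb_{lm},\label{rw}\\
\sum_m\beta_mu_{j,k+m}&=u_{j+1,k}+\h ku_{j,k-1}+\sum_{l<k}\tilde\omega_lu_{j,k-1-l}+a_{0j}u_{0k}+\sum_{m,n}\beta_{m+n+1}b_{km}u_{jn},\label{ru}\\
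\sum_m\beta_mv_{j,k+m}&=v_{j+1,k}-\h kv_{j,k-1}+\sum_{l<k}\tilde\omega_lv_{j,k-1-l}-\sum_{m,n}\beta_{m+n+1}b_{nk}v_{jm}.\label{rv}
\end{align}
The operator $Y$ gives four mirror relations. They are obtained by exchanging $\alpha$ with $\beta$, $a$ with $b$, $\omega$ with $\tilde\omega$, $u_{jk}$ with $v_{kj}$, and $\h$ with $-\h$. For example, the mirror of (\ref{ra}), together with $b_{l0}=0$, gives
\begin{equation}\label{rb}
b_{lk}=-\sum_{s=0}^{k-1}\sum_{m,n}\alpha_{m+n+1}\,u_{m,l+s}\,v_{n,k-1-s}.
\end{equation}

Thus $b_{lk}$ is bilinear in entries of $u$ and $v$ with first index $<p$ and second index $<l+k$. Likewise $a_{ij}$ is bilinear in entries with first index $<i+j$ and second index $<q$. By (\ref{rw}), $\tilde\omega_l$ is bilinear in entries with first index $<p$ and second index $<l+q$. So (\ref{ru}) and (\ref{rv}) express the entries with index $(j,k+q)$ as polynomials in $\h$ and the entries with indices
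\begin{equation}\label{lower}
(j+1,k),\qquad\text{or}\qquad(j',k')\ \text{ with }\ j'\le\max(j,p-1),\ \ k'<k+q.
\end{equation}
Order the indices $(j,k)$ lexicographically by the pair of numbers
\[
\frac jp\,\mathbf 1_{j\ge p}+\frac kq\,\mathbf 1_{k\ge q},\qquad\frac j{p+1}+\frac k{q+1}.
\]
Each index has finitely many predecessors. Passing from $(j,k+q)$ to an index of the second kind in (\ref{lower}) lowers the first number. Passing to $(j+1,k)$ does not raise the first number, and it lowers the second because $pq>1$. The mirror relations treat the index $(j+p,k)$ in the same way.

By induction, all $u_{jk},v_{jk}$ lie in $\mathcal P$ with the stated degrees. The bilinear expressions $a,b,\omega,\tilde\omega$ then lie in $\nn$. Modulo $\h$ and $\nn$, each step of the induction is a reduction by $W'-x$ or $V'-y$. This proves (i), and (ii) except for $\psi,\tilde\psi$.

Write $\tilde V=\sum\tilde V_mx^m$ and $W=\sum W_my^m$. Comparing polynomial parts gives
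\begin{align*}
\nabla e_0&=\sum_m\tilde V_me_m+(t+\h)e_0-\sum_{m,n}W_{m+n+1}u_{0n}f_m,\\
\nabla f_0&=-\sum_mW_mf_m+\sum_{m,n}\tilde V_{m+n+1}v_{n0}e_m.
\end{align*}
The first component of $\nabla e_0$ is $\tilde V+\h+x\omega+\psi$, and the second component of $\nabla f_0$ is $-W+\tilde\psi$. Their negative powers therefore give (ii) for $\psi$ and $\tilde\psi$.

Now expand $\nabla e_j$ in the basis, noting that $t=\omega_0$ lies in $\nn$. The coefficient of $e_i$ has degree $0$ and is congruent to the coefficient of $x^i$ in $\tilde Vx^j$. The coefficient of $f_m$ has degree $1$. The coefficient of $y^{-k-1}$ in the second component thus expresses $Du_{jk}$ as an element of degree $1$, with
\[
Du_{jk}\equiv\sum_mW_mu_{j,k+m}+\sum_m\tilde V_mu_{j+m,k}.
\]
In the same way, the first component of $\nabla f_k$ expresses $Dv_{jk}$ as an element of degree $-1$, with
\[
Dv_{jk}\equiv-\sum_m\tilde V_mv_{j+m,k}-\sum_mW_mv_{j,k+m}.
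\]
Since $\tilde V+W=S$ in $\mathcal Q$, this proves (iii).
\end{proof}

The partition function is recovered from the formula
\begin{equation}\label{trace}
D\log\frac{\tau_N}{\tau_N^G}=[x^{-1}]\,\tilde V\frac{\phi'}\phi-[y^{-1}]\,W\frac{\chi'}\chi-\sum_{i,j}\tilde V_{i+j+1}a_{ij}+\sum_{l,k}W_{l+k+1}b_{lk},
\end{equation}
which is derived in Appendix \ref{appB}. Since $D(\phi'/\phi)=\psi'$ and $D(\chi'/\chi)=\tilde\psi'$, Lemma \ref{closure} shows that $D^2\log(\tau_N/\tau_N^G)$ lies in $\mathcal P$, with degree $0$.

\subsection{The system and its linear part}

\begin{proposition}\label{system}
There are a holomorphic map $\Phi(w,t,\h)$ and holomorphic functions $H,r$, defined near the origin of $\C^{2pq-2}\times\C^2$ and depending only on $V,W$, with the following properties.
\begin{enumerate}
\item[(i)] $\Phi(0)=0$, and $M_0:=\partial_w\Phi(0)$ has spectrum $\mathcal C\cup-\mathcal C$. A simple critical value is a simple eigenvalue.
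\item[(ii)] For each regular $\theta$ and integer $N\ge0$ there is a solution of
\begin{equation}\label{ode}
Dw=\Phi(w,N\h,\h)
\end{equation}
which tends to $0$ as $\h\to0$ in $|\arg\h-\theta|\le\pi/2$, and along which
\begin{equation}\label{Hr}
D^2\log\frac{\tau_N}{\tau_N^G}=H(w,N\h,\h),\qquad\frac{\tau_{N+1}\tau_{N-1}}{\tau_N^2}=r(w,N\h,\h).
\end{equation}
In the second identity $N\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mm\subset\mathcal Q$ be the ideal generated by $x$ and $y$, and put
\[
E:=\frac{V'(x)}x\,\frac{W'(y)}y-1 .
\]
Then $xE=yE=0$ in $\mathcal Q$, and $E(0,0)=1/\gamma\ne0$. Hence $\mathcal Q=\C E\oplus\mm$, and $\mm$ is the sum of the local algebras of the critical points other than the origin. Multiplication by $S$ on $\mm$ therefore has spectrum $\mathcal C$, and a simple critical value has multiplicity one.

Put $\hat u:=u/u_{00}$ and $\hat v:=u_{00}v$. Polynomials of degree $0$ are unchanged by this rescaling. The entries of $\hat u,\hat v$ are rational functions of the ratios $B_{jk}/B_{00}$, regular where $\tau_N\tau_{N+1}\ne0$. Under $B_{jk}\mapsto\lambda^{j+k}B_{jk}$, the entry $\hat u_{jk}$ is multiplied by $\lambda^{j+k}$ and $\hat v_{jk}$ by $\lambda^{j+k+2}$. The Gaussian limit of Section \ref{thimbles} gives
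\[
\hat u_{jk}=O(|\h|^{(j+k)/2}),\qquad\hat v_{jk}=O(|\h|^{1+(j+k)/2}).
\]
So $\hat u$ tends to evaluation at the origin, and $\hat v\to0$. Set
\[
w:=(\hat u|_\mm,\ \hat v|_\mm).
\]
Then $w\to0$. Since $\hat u(1)=1$, the pair $(\hat u,\hat v)$ is determined by $w$ and $\hat v(E)$.

We eliminate $\hat v(E)$ by the relation $t=\tilde\omega_0$. When $\hat u$ is evaluation at the origin and $\h=0$, the part of (\ref{rb}) linear in $\hat v$ is $b_{0k}=-\hat v(y^{k-1}V'/x)$. Hence (\ref{rw}) reads
\[
t=\hat v(E)+\text{terms of order at least two in }(w,\hat v(E),\h).
\]
By the implicit function theorem, $\hat v(E)$ is a holomorphic function of $(w,t,\h)$, equal to $t$ to first order. This gives $H$, and $r:=\hat v_{00}$ by (\ref{norm}).

Finally, Lemma \ref{closure}(iii) expresses $D\hat u$ and $D\hat v$ as polynomials in $\hat u,\hat v,\h$. An element of $\nn$ of degree $-1$ is at least quadratic in $v$. Hence, for $f\in\mm$,
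\begin{align*}
D\hat u(f)&=\hat u(Sf)-\hat u(S)\hat u(f)+O(|\h|+|\hat v|),\\
D\hat v(f)&=-\hat v(Sf)+\hat u(S)\hat v(f)+O\bigl(|\hat v|(|\h|+|\hat v|)\bigr).
\end{align*}
Substituting for $\hat v(E)$ gives (\ref{ode}), with $\Phi(0)=0$. Since $S\in\mm$, the terms containing $\hat u(S)$ are quadratic in $w$. So $M_0$ is block triangular, and its diagonal blocks are the transposes of multiplication by $S$ and $-S$ on $\mm$.
\end{proof}

\section{Continuation to complex $N$ and Borel summation}\label{sec3}

\subsection{Sectorial solutions}

On functions of two independent variables $(t,\h)$ we put $D:=\h(\h\partial_\h+t\partial_t)$. This restricts to $\h^2d/d\h$ on every line $t=N\h$, $N\in\C$. A \emph{small solution} is a sectorial function $w=O(|t|+|\h|)$ satisfying
\begin{equation}\label{pde}
Dw=\Phi(w,t,\h).
\end{equation}
We state the next result for general $\Phi$, since it will be applied to a second system in Section \ref{sec4}.

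\begin{proposition}\label{sect}
Let $\Phi$ be holomorphic near the origin, with $\Phi(0)=0$ and $M_0=\partial_w\Phi(0)$ invertible.
\begin{enumerate}
\item[(a)] Suppose that $e^{i\theta}\R$ contains no eigenvalue of $M_0$ for $\theta_1<\theta<\theta_2$. Then there is a small solution over $(\theta_1-\frac\pi2,\theta_2+\frac\pi2)$. For any such $\theta$ and any $N\in\C$, a solution of (\ref{ode}) tending to $0$ in $|\arg\h-\theta|\le\frac\pi2$ agrees with it on the line $t=N\h$, for small $\h$.
\item[(b)] The difference of two small solutions over the same arc is flat.
\item[(c)] If $G$ is holomorphic near the origin and $w$ is a small solution, then $G(w,t,\h)$ has a Gevrey expansion, independent of the choice of $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $z=1/\h$ and $\Psi:=\Phi-M_0w$. At fixed $N$ the equation is
\[
\frac{dw}{dz}+M_0w=-\Psi(w,N/z,1/z).
\]
Let $I\subset(\theta_1,\theta_2)$ be a compact interval. Its length is less than $\pi$. Let $\Omega_R$ be the union of the half-planes $\operatorname{Re}(e^{i\theta}z)>R$, $\theta\in I$.

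The vector $\nu:=ie^{-i\theta}$ is parallel to the boundary of the half-plane, and $\operatorname{Re}(\nu\lambda)\ne0$ for every eigenvalue $\lambda$. Let $\Pi_\pm$ be the spectral projections of $M_0$ for $\pm\operatorname{Re}(\nu\lambda)>0$. They do not depend on $\theta\in I$. For $f$ bounded and holomorphic in $\Omega_R$, set
\[
(\mathcal Gf)(z):=\nu\int_0^\infty\Bigl(e^{-s\nu M_0}\Pi_+f(z-s\nu)-e^{s\nu M_0}\Pi_-f(z+s\nu)\Bigr)ds,
\]
using any $\theta\in I$ whose half-plane contains $z$. These $\theta$ form an interval, so by Cauchy's theorem the choice does not matter. Then $\mathcal Gf$ solves $w'+M_0w=f$. It is the only bounded solution, since no nonzero solution of the homogeneous equation is bounded on a line parallel to $\nu$. The norm of $\mathcal G$ on bounded holomorphic functions is bounded independently of $R$.

On $\Omega_R$ we have $|t|+|\h|\le(1+|N|)/R$. Also
\[
\Psi=O(|w|^2+|t|+|\h|),\qquad\partial_w\Psi=O(|w|+|t|+|\h|).
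\]
Hence there is $R_0$ such that, for
\begin{equation}\label{R0}
R>R_0(1+|N|),
\end{equation}
the map $w\mapsto-\mathcal G\Psi(w,N/z,1/z)$ is a contraction of a ball whose radius is independent of $N$ and $R$. Its fixed point is holomorphic in $(N,z)$ and satisfies $|w|\le C(1+|N|)/R$. By uniqueness, the fixed points for different $R$ and $I$ continue one another. Taking $I=\{\theta\}$ and $R$ large gives the uniqueness assertion.

Suppose that $\arg\h$ is at distance less than $\frac\pi2-\delta$ from $I$. Then $z\in\Omega_R$ with $R=|z|\sin\delta$. With $N=t/\h$, condition (\ref{R0}) becomes $|t|+|\h|<R_0^{-1}\sin\delta$, and the bound becomes $w=O(|t|+|\h|)$. This proves (a).

(b) At fixed $N$, the difference $d$ of two small solutions satisfies $d'=-Md$, with $M=M_0+O(|t|+|\h|)$. Thus $|d|\le C|d'|$, and Cauchy's estimate gives
\[
|d(z)|\le\tfrac12\max_{|\zeta-z|=2C}|d(\zeta)|.
\]
For $(t,\h)$ in a slightly smaller sectorial domain, the disc $|\zeta-z|\le\delta|z|$ at fixed $N$ stays in the original domain, for some $\delta>0$. So the inequality can be iterated $\lfloor\delta|z|/2C\rfloor$ times, and $d$ is flat.

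(c) The arcs in (a) cover the circle. By (b) and (RS), the assertion holds for the solutions constructed there. By (b) it holds for all others.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Apply Proposition \ref{sect} to the system of Proposition \ref{system}, whose linear part is invertible by (\ref{hyp}). For regular $\theta$, let $w_\theta$ be the small solution belonging to the maximal interval of regular directions containing $\theta$. Put $H_\theta:=H(w_\theta,t,\h)$. By uniqueness and (\ref{Hr}), for every integer $N\ge0$ and small $\h$,
\begin{equation}\label{Hint}
H_\theta(N\h,\h)=D^2\log(\tau_N/\tau_N^G).
\end{equation}

By (\ref{gauss}) and Cauchy's estimate, the right side is $O(\h^3)$. View the Gevrey expansion of $H_\theta$ as a power series in $(t,\h)$. Its homogeneous parts of degree at most $2$ vanish on infinitely many lines, and so are zero. Hence $H_\theta=O((|t|+|\h|)^3)$, and we may define
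\begin{equation}\label{Fdef}
\mathcal F_\theta(t,\h):=\int_0^1\frac{1-s}{s^3}\,H_\theta(st,s\h)\,ds .
\end{equation}
This is a sectorial function of size $O((|t|+|\h|)^3)$. At fixed $N$, the definition reads $\h^{-2}\mathcal F_\theta=\int_z^\infty(\zeta-z)H_\theta\,d\zeta$, so that $D^2(\h^{-2}\mathcal F_\theta)=H_\theta$.

For integer $N$, the difference $\h^{-2}\mathcal F_\theta-\log(\tau_N/\tau_N^G)$ is therefore affine in $z$. It tends to $0$, so it vanishes. This proves (\ref{exact}) for the function (\ref{Fdef}), when $\h$ is small depending on $N$. Both sides of (\ref{exact}) are holomorphic in the sector $N|\h|<\varepsilon$, $|\arg\h-\theta|<\frac\pi2$, where $\varepsilon$ is independent of $N$. The identity thus holds in that whole sector.

The differences of the $H_\theta$ are flat, and by (\ref{Fdef}) so are those of the $\mathcal F_\theta$. By (RS), the $\mathcal F_\theta$ have a common Gevrey expansion. By (\ref{exact}) and (\ref{genus}), this expansion agrees with $\sum_g\h^{2g}F_g(t)$ on all lines $t=N\h$, $N\ge1$. The two power series in $(t,\h)$ are therefore equal. Finally, (W) gives the assertions about $\mathcal B$ and shows that (\ref{Fdef}) is the Borel sum (\ref{borel}). \qed

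\begin{remark}
By Lemma \ref{interp}, $\mathcal F_\theta$ is the only bounded sectorial function over its arc which takes the values prescribed by (\ref{exact}). The same lemma extends the second identity in (\ref{Hr}) to complex $N$:
\begin{equation}\label{toda}
r(w_\theta,t,\h)=\gamma t\,\exp\frac{\mathcal F_\theta(t+\h,\h)-2\mathcal F_\theta(t,\h)+\mathcal F_\theta(t-\h,\h)}{\h^2}.
\end{equation}
Indeed, the exponent is bounded by Cauchy's estimate, and the two sides agree for $N=1,2,\dots$ by (\ref{exact}) and (\ref{gauss}).
\end{remark}

\section{Stokes jumps and large genus asymptotics}\label{sec4}

\subsection{The difference of adjacent solutions}

Let $\vartheta$ be a singular direction, and let $w_\pm$ be the solutions for the adjacent intervals of regular directions. Both are defined over $|\arg\h-\vartheta|<\frac\pi2$. Put
\[
d:=w_+-w_-,\qquad J:=\h^{-2}(\mathcal F_+-\mathcal F_-),\qquad\eta:=|t|+|\h|.
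\]
Then
\begin{equation}\label{lin}
Dd=Md,\qquad D^2J=L\cdot d,
\end{equation}
where $M$ and $L$ are the averages of $\partial_w\Phi$ and $\partial_wH$ over the segment $[w_-,w_+]$. They are holomorphic functions of $(w_+,w_-,t,\h)$. Decompose $d=\dpar+d_\perp$ by spectral projections of $M_0$, where $\dpar$ belongs to the eigenvalues on the ray $e^{i\vartheta}\R_+$.

\begin{lemma}\label{slave}
We have $|d_\perp|=O(\eta\,|\dpar|)$. If $\kappa>0$ is less than the modulus of every eigenvalue on the ray, then $\mathcal F_+-\mathcal F_-=O(e^{-\kappa/|\h|})$ for $\arg\h=\vartheta$, uniformly for small $t$.
\end{lemma}

\begin{proof}
Take the cone $\mathcal K=\{|\arg z+\vartheta|\le\frac\pi2-\delta\}$. For small $\delta$ it contains, for each eigenvalue $\lambda$ off the ray, a vector $\nu_\lambda$ with $\operatorname{Re}(\lambda\nu_\lambda)<0$.

Fix $N$ and a point $z\in\mathcal K$ at which $\eta$ is small. On $z+\mathcal K$ we have $d'+M_0d=O(\eta|d|)$, with $\eta$ evaluated at $z$. Let $m$ be the supremum of $|d|$ on this set. Integrating each component of $d_\perp$ from infinity along its direction $\nu_\lambda$ gives $\sup|d_\perp|\le C\eta m$. Integrating $\dpar$ along segments from $z$, on which its propagator decays exponentially, gives $\sup|\dpar|\le C|\dpar(z)|+C\eta m$. For small $\eta$ it follows that $m\le2C|\dpar(z)|$. This proves the first assertion.

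Consequently $\dpar'=-M_0\dpar+O(\eta|\dpar|)$. Choose $\kappa'>\kappa$, still below the moduli of the eigenvalues on the ray. For $R_1$ large, $\arg z=-\vartheta$ and $|z|\ge R_1(1+|N|)$, Gronwall's inequality gives
\[
|d(z)|\le C\exp\bigl(-\kappa'(|z|-R_1(1+|N|))\bigr).
\]
Since $|N|=|t||z|$, this is $O(e^{-\kappa|z|})$ for small $t$. Now use (\ref{Fdef}).
\end{proof}

\subsection{Derivation of formula (\ref{jump})}

Let $\vartheta=\arg c$, with $c$ simple and $K\ne0$. Then $\dpar$ is a scalar. Limits at fixed $N$ are taken along $\arg\h=\vartheta$.

\smallskip\noindent\emph{Integer $N$.}
For $N=0$, the nonzero entries of $w$ are the ratios $B_{jk}/B_{00}$ for basic $(j,k)\neq(0,0)$. Since $x_cy_c\neq0$, formula (\ref{PL}) and Lemma \ref{slave} show that
\begin{equation}\label{N0}
\dpar\,e^{c/\h}\ \text{ has a nonzero limit},\qquad J=0\qquad(N=0).
\end{equation}
For $N\ge1$, $J$ is the logarithm of the ratio of the two bimoment determinants. The $(j,k)$ entry of the inverse $N\times N$ bimoment matrix is $O(|\h|^{-(j+k)/2})/B_{00}$, and its last diagonal entry is $\tau_{N-1}/\tau_N$. That entry dominates the first variation of the determinant, and higher variations are exponentially smaller. So (\ref{PL}) and (\ref{gauss}) give
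\begin{equation}\label{Nint}
J=\frac K{\Gamma(N)}\Bigl(\frac\rho\h\Bigr)^{N-1}e^{-c/\h}\,(1+o(1))\qquad(N=1,2,\dots).
\end{equation}

\smallskip\noindent\emph{The form of the jump.}
Let $\mathcal E$ be the algebra of sectorial functions over $|\arg\h-\vartheta|<\frac\pi2$ that have an asymptotic expansion in $\h$, uniformly in $t$. Each element has a formal Taylor series in $(t,\h)$. Put
\[
y_\perp:=d_\perp/\dpar,\qquad y_0:=J/\dpar,\qquad y_1:=DJ/\dpar,\qquad\Lambda:=D\dpar/\dpar .
\]
By Lemma \ref{slave}, $y_\perp=O(\eta)$ and $\Lambda=c+O(\eta)$. Also $D^2J=(L_0+O(\eta))\dpar$ for a constant $L_0$. Along the ray from $z$ to infinity,
\[
J(z)=\int_z^\infty(\zeta-z)\,D^2J\,d\zeta,\qquad\dpar(\zeta)=\dpar(z)\,e^{-(c+O(\eta))(\zeta-z)}.
\]
Hence $y_0=L_0/c^2+O(\eta)$, and similarly $y_1=L_0/c+O(\eta)$. These bounded quotients extend holomorphically across the zero set of $\dpar$, which is a proper subset by (\ref{N0}).

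By (\ref{lin}), $\Lambda=M_{\parallel\parallel}+M_{\parallel\perp}y_\perp$ and
\[
Dy_\perp=M_{\perp\parallel}+(M_{\perp\perp}-\Lambda)y_\perp,\qquad Dy_0=y_1-\Lambda y_0,\qquad Dy_1=L\cdot(1,y_\perp)-\Lambda y_1 .
\]
So $(w_+,w_-,y_\perp,y_0-L_0/c^2,y_1-L_0/c)$ is a small solution of a system of the form (\ref{pde}). The linear part of this system is block triangular. Its eigenvalues are those of $M_0$, the numbers $\lambda-c$ for eigenvalues $\lambda\ne c$ of $M_0$, and $-c$. None is zero, so Proposition \ref{sect}(c) shows that $y_\perp,y_0,\Lambda\in\mathcal E$.

Write $\Lambda=c+\Lambda_1t+\Lambda_2\h+\Lambda_*$, with constants $\Lambda_1,\Lambda_2$ and $\Lambda_*=O(\eta^2)$. Integration at fixed $N$ gives
\[
\dpar=\sigma_0(N)\,\h^{\Lambda_1N+\Lambda_2}\exp\Bigl(-\frac c\h+\frac1\h\int_0^1\Lambda_*(st,s\h)\frac{ds}{s^2}\Bigr),
\]
where $\sigma_0$ is entire. The integral belongs to $\mathcal E$ and is $O(\eta^2)$. Define $c(t)$ as $c$ minus its limit at $\h=0$. Then $c(t)=c+O(t^2)$, and the exponential equals $e^{-c(t)/\h}$ times an element of $\mathcal E$ with constant term $1$.

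By (\ref{N0}), $\Lambda_2=0$ and $y_0$ vanishes at $t=0$. Thus $y_0=tG_1$ with $G_1\in\mathcal E$. By (\ref{Nint}), the Taylor series of $G_1$ is not zero. Let $k$ be the degree of its lowest homogeneous part. Comparing powers of $\h$ in (\ref{Nint}) gives $\Lambda_1N+1+k=1-N$ for all but finitely many positive integers $N$. Hence $\Lambda_1=-1$ and $k=0$, so that $G_1$ is invertible in $\mathcal E$. We have proved that
\begin{equation}\label{Jform}
J=\sigma(N)\Bigl(\frac\rho\h\Bigr)^{N-1}e^{-c(t)/\h}\mu(t,\h),
\end{equation}
where $\mu\in\mathcal E$ has constant term $1$, and $\sigma$ is entire with $\sigma(N)=K/\Gamma(N)$ for $N=1,2,\dots$.

\smallskip\noindent\emph{The function $\sigma$.}
We compute $r(w_+,t,\h)-r(w_-,t,\h)$ in two ways. First, it is $\dpar$ times an element of $\mathcal E$, and so equals $JG_2/t$ with $G_2\in\mathcal E$. Second, by (\ref{toda}) and (\ref{Jform}), at fixed $N\neq0$ it equals
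\[
\gamma t\,(\rho/\h)^Ne^{-c/\h}\bigl(\sigma(N+1)+o(1)\bigr).
\]
Therefore
\[
\sigma(N)\,G_2(N\h,\h)\,(1+o(1))=\gamma\rho N^2\h\,\bigl(\sigma(N+1)+o(1)\bigr).
\]
At positive integers this says that $G_2(N\h,\h)\sim\gamma\rho N\h$. Hence $G_2=\gamma\rho t+O(\eta^2)$. Substituting back gives $\sigma(N)=N\sigma(N+1)$ for all complex $N$.

So $\Gamma(N)\sigma(N)$ has period $1$. It is holomorphic for $\operatorname{Re}N>0$, and hence entire. For $1\le\operatorname{Re}N\le2$, evaluate (\ref{Jform}) at $\h=\varepsilon e^{i\vartheta}/|N|$, with $\varepsilon$ small and fixed. There $J=O(|\h|^{-2})$ and $|\mu|\ge\frac12$, so $|\Gamma(N)\sigma(N)|\le Ce^{C|N|}$. A periodic entire function with this growth is a finite sum $\sum K_me^{2\pi imN}$. Its value at $N=1$ is $K$. This proves (\ref{jump}).

\subsection{Derivation of formula (\ref{largeg})}

Cut a small disc $|\h|\le\varepsilon$ along the singular rays, and take the corresponding $\mathcal F_\theta$ in each sector. Applying Cauchy's formula to this piecewise holomorphic function and expanding at $\h=0$ gives
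\[
F_g(t)=\frac1{2\pi i}\sum_{\vartheta\ \mathrm{singular}}\int_0^{\varepsilon e^{i\vartheta}}(\mathcal F_+-\mathcal F_-)\,\frac{d\h}{\h^{2g+1}}+O(\varepsilon^{-2g}).
\]
Since $\mathcal B$ is odd in $\xi$, we have $\mathcal F_{\theta+\pi}(t,-\h)=\mathcal F_\theta(t,\h)$. Thus the rays through $c$ and $-c$ contribute equally. By Lemma \ref{slave}, there is $\kappa>|c|$ such that, uniformly for small $t$,
\begin{equation}\label{disp}
F_g(t)=\frac1{\pi i}\int_0^{\varepsilon c/|c|}J\,\h^{1-2g}\,d\h+O\bigl((2g)!\,\kappa^{-2g}\bigr).
\end{equation}

Fix $t$ as in the theorem, so small that $|A_m|<\kappa$ and $|\arg(A_m/c)|<\min(\delta,1)/2$ whenever $K_m\ne0$. Insert (\ref{jump}) in (\ref{disp}). In the $m$th term, rotate the path to $\arg\h=\arg A_m$, at a cost $O(\varepsilon^{-2g})$. On the new path $|\arg N|\le\pi-\delta/2$. By Stirling's formula, the $m$th term of $J$ there equals
\[
K_m\Bigl(\frac t{2\pi\h}\Bigr)^{1/2}\frac\h\rho\,e^{-A_m/\h}\bigl(\mu_0(t)+O(\h)\bigr).
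\]
The substitution $\h=A_m/s$ reduces its integral to Euler's integral for $\Gamma(2g-\frac52)$, with relative error $O(1/g)$. The remaining errors are exponentially smaller. This proves (\ref{largeg}), and completes the proof of Theorem \ref{thm2}. \qed

\begin{remark}
If $V$ and $W$ are even, the critical points occur in pairs $\pm(x_c,y_c)$. Theorem \ref{thm2} then holds with such a pair counted as one point, and with $K$ defined by (\ref{PL}) for even $f$. Indeed, the entries of $w_\theta$ with $j+k$ odd vanish at integer $N$, hence identically by Lemma \ref{interp}. In the system for the remaining entries $c$ is a simple eigenvalue, and the proof is unchanged.
\end{remark}

\begin{remark}
The jump across the ray through $-c$ follows from (\ref{jump}) by $\h\mapsto-\h$. It carries the factor $1/\Gamma(-N)$, and so is invisible in the matrix integrals themselves, although it supplies half of (\ref{largeg}). These are the instantons of opposite action discussed in \cite{MSS}.
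\end{remark}

\begin{remark}
As a check, take the one-matrix potential $U=x^2/2-x^3/3$, for which $c=\frac16$, $\rho=1$ and $K=i$. Differentiating (\ref{disp}) at $t=0$ gives $F_g'(0)\sim6^{2g-2}\Gamma(2g-2)/\pi$. This agrees with the exact count of cubic maps with one face \cite{WL}, which is $F_g'(0)=(6g-4)!/(12^g\,g!\,(3g-2)!)$.
\end{remark}

\section{Summary and further related questions}

At small 't~Hooft coupling, the generating functions of maps determine the two-matrix integral exactly, at every finite $N$. Their Borel sum is also the unique bounded sectorial interpolation of the free energy to complex $N$. When the nearest critical value is simple and $K\neq0$, their growth with the genus is given by the tunnelling amplitude.

Several questions are not settled here. The admissible range of $t$ depends on $\theta$, and we have not followed it up to a phase transition. Only the sum of the constants $K_m$ has been computed. We have also not studied the continuation of $\mathcal B$ to other sheets, or expansions with several cuts.

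\appendix

\section{Appendix: Relation to hermitian models and Schur function expansions}\label{appA}

Suppose first that $S_2$ is real and positive definite. The Harish-Chandra--Itzykson--Zuber formula \cite{IZ} identifies Gaussian eigenvalue averages of products of power sums with Gaussian matrix averages of products of traces. Wick's theorem then writes the expansion of $\log(Z_N^\theta/Z_N^G)$ at fixed $N$ as a sum over connected two-coloured ribbon graphs, with vertices of degree at least $3$. A graph of genus $g$ with $n$ faces carries the factor $N^n\h^{2g-2+n}=\h^{2g-2}t^n$, and there are finitely many graphs for given $g,n$. This is (\ref{genus}). The coefficient of each power of $\h$ is rational in $\alpha_1,\beta_1$, so the identity holds whenever $\alpha_1\beta_1\ne1$.

If $\alpha_1=\beta_1=0$, the Gaussian bimoment matrix is diagonal. The double Schur function expansion of \cite{HO} then takes the form
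\[
\exp\sum_g\h^{2g-2}F_g(t)=\sum_\lambda(-1)^{|\lambda|}\prod_{(i,j)\in\lambda}\bigl(t+\h(j-i)\bigr)\,s_\lambda(\mathbf t^{(1)})\,s_\lambda(\mathbf t^{(2)}),
\]
where $\sum t_k^{(1)}x^k=-V/\h$ and $\sum t^{(2)}_ky^k=-W/\h$. Theorem \ref{thm1} sums this series for complex $N$ as well, when it no longer truncates to $\ell(\lambda)\le N$.

\begin{proof}[Proof of Corollary \ref{cor}]
The function $S$ is proper on $\R^2$, and its only real critical point is a nondegenerate minimum. For $\xi>0$, the real level set $\{S=\xi\}$ is therefore a single oval, which depends analytically on $\xi$ and continues the vanishing cycle. Hence $I_f$ is analytic along $[0,\infty)$, and
\[
\int_{\R^2}fe^{-S/\h}dx\,dy=\int_0^\infty e^{-\xi/\h}I_f(\xi)\,d\xi .
\]
Since $\mathcal C$ is finite, $I_f$ extends with polynomial growth to a sector about the positive axis. By (\ref{laplace}), the integral over $\R^2$ equals $\la f\ra_\theta$ for small $\theta\ne0$ and $\h>0$. By the Harish-Chandra--Itzykson--Zuber formula, the ratio of matrix integrals is $Z_N^\theta/Z_N^G$ at $\h=t/N$. Theorem \ref{thm1} applies for all $N\ge1$ when $t<\varepsilon\cos\theta$. The logarithms agree because both are continuous in $t$ and tend to $0$ as $t\to0$.
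\end{proof}

\section{Appendix: Derivation of formula (\ref{trace})}\label{appB}

Let $e_j^\circ,f_k^\circ$ be the basis of $\mathcal U^\circ$ of the form (\ref{basis}), with coefficients $a^\circ_{ij},b^\circ_{lk}$. Let $P_0,\dots,P_{N-1}$ be the polynomials of degree $<N$ with $\la P_ky^l\ra=\delta_{kl}$ for $l<N$. Let $\Pi P:=\sum_{k<N}\la Py^k\ra P_k$. By (\ref{U}),
\[
\Pi x^{N+j}=-\sum_ia^\circ_{ij}x^{N-1-i},\qquad b^\circ_{lk}=\la P_{N-1-k}\,y^{N+l}\ra\quad(k<N),
\]
while $a_{ij}^\circ=0$ for $i\ge N$ and $b_{lk}^\circ=0$ for $k\ge N$. Differentiating the determinant and using (\ref{DB}), we obtain
\begin{align*}
D\log\tau_N&=\sum_{j<N}[x^j]\,\Pi\bigl(\tilde Vx^j+\h(j+1)x^j\bigr)+\sum_{k<N}\la P_kWy^k\ra\\
&=\frac{\h N(N+1)}2-\sum_{i,j}\tilde V_{i+j+1}a_{ij}^\circ+\sum_{l,k}W_{l+k+1}b_{lk}^\circ .
\end{align*}
By (\ref{gauss}), the first term is $D\log\tau_N^G$.

It remains to pass from $\mathcal U^\circ$ to $\mathcal U$. Write $\phi=\sum\phi_ix^{-i}$. Then $e_j$ is obtained by dividing the components of $\sum_{i\le j}\phi_ie^\circ_{j-i}$ by $\phi$ and $\chi$. Put $a(x,\zeta):=\sum a_{ij}x^{-i-1}\zeta^{-j-1}$, and define $a^\circ,b,b^\circ$ as series in the same way. Summing the first components against $\zeta^{-j-1}$ gives
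\[
\frac1{\zeta-x}+a(x,\zeta)=\frac{\phi(\zeta)}{\phi(x)}\Bigl(\frac1{\zeta-x}+a^\circ(x,\zeta)\Bigr).
\]
After cancelling the pole, set $\zeta=x$. This gives $a^\circ(x,x)=a(x,x)-\phi'/\phi$. Likewise $b^\circ(y,y)=b(y,y)-\chi'/\chi$. The two sums in $D\log\tau_N$ are $[x^{-1}]\,\tilde Va^\circ(x,x)$ and $[y^{-1}]\,Wb^\circ(y,y)$, so (\ref{trace}) follows.

\end{document}
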